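\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[equation]{Claim}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\rd}{\mathbb{R}^d}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sbf}{{\bf S}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\PP}{\mathsf{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

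\title[Lipschitz Maps onto Cubes]{Lipschitz Maps onto Cubes and Uniformly Rectifiable Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact subset $A$ of an $n$-dimensional uniformly rectifiable set can be mapped, by a 1-Lipschitz map, onto an $n$-dimensional cube of volume comparable to $H^n(A)$. In particular, every subset of $\rn$ of positive Lebesgue measure has a cube as a Lipschitz image. This answers a question of Laczkovich in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is motivated by a question of Laczkovich \cite{La}: can every subset of $\rn$ of positive Lebesgue measure be mapped onto a cube by a Lipschitz map? For a compact set $A$ on the line, the function $x\mapsto |A\cap(-\infty,x]|$ does this. In the plane the answer is again yes, by a theorem of Preiss (see \cite{ACP1}). Matou\v{s}ek \cite{Ma} gave a proof based on the Erd\H{o}s--Szekeres lemma on monotone subsequences, and Jones observed that the planar case also follows from a theorem of Uy \cite{Uy} on Lipschitz analytic functions. These arguments are two-dimensional, and the question has remained open for $n\geq3$; see \cite{ACP2,KMZ}, and see \cite{ST} for an obstruction to extending the combinatorial lemma. The related stretching maps of Fischer and Kneuss \cite{FK} are likewise confined to the plane.

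One may ask the same question about $n$-dimensional sets in a larger space. Keleti, M\'ath\'e and Zindulka \cite{KMZ} showed that a compact metric space of Hausdorff dimension strictly greater than $n$ has a Lipschitz map onto $[0,1]^n$. In the critical dimension, size alone is not enough. Vitushkin, Ivanov and Melnikov \cite{VIM} (see also \cite{Ke}) constructed a compact planar set of positive length which has no Lipschitz map onto a segment.

We show that inside a uniformly rectifiable set, size alone is enough, and that the measure of a subset determines, up to a constant, how large a cube it can cover. The terminology is reviewed below.

\begin{theorem}\label{t1}
Let $1\le n<d$, and let $E\subset\rd$ be an $n$-dimensional UR set. For every compact set $A\subset E$ there is a 1-Lipschitz map $f:\rd\to\rn$ such that
\[
f(A)=f(\rd)=[0,a]^n,\qquad a^n\geq c\,H^n(A).
\]
The constant $c>0$ depends only on $n$, $d$ and the UR character of $E$.
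\end{theorem}

Since necessarily $a^n\le H^n(A)$, the estimate is optimal apart from the value of $c$. When $E$ is an $n$-plane we obtain the answer to Laczkovich's question. This case is proved separately, with an explicit constant, and is one of the two ingredients of Theorem \ref{t1}.

\begin{theorem}\label{t2}
Let $n\geq1$. For every compact set $A\subset\rn$ there is a 1-Lipschitz map $f:\rn\to\rn$ such that
\[
f(A)=f(\rn)=[0,a]^n,\qquad a=\frac{|A|^{1/n}}{16\,n^{3/2}}.
\]
Hence, by inner regularity, every measurable subset of $\rn$ of positive measure can be mapped onto $[0,1]^n$ by a Lipschitz map.
\end{theorem}

There is also a discrete form of this statement.

\begin{corollary}\label{c1}
Let $Y\subset\Z^n$ be finite, and let $N$ be an integer with $1\le N\le(\#Y)^{1/n}/(32n^2)$. Then there is a $(1+\sqrt n)$-Lipschitz map of $Y$ onto $\{1,\dots,N\}^n$.
\end{corollary}

For $n\ge2$ some loss in cardinality is unavoidable here. If $\#Y=N^n$, no bound on the Lipschitz constant independent of $N$ is possible, by the solution of Feige's problem due to Dymond, Kalu\v{z}a and Kopeck\'a \cite{DKK}.

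To our knowledge, Theorem \ref{t2} is new for every $n\geq3$, even in qualitative form. Theorem \ref{t1} does not follow from it by the usual approximation results. Very big pieces of bi-Lipschitz images \cite{DS1} give a constant which degenerates as $A$ becomes sparse in $E$, whereas our constant does not depend on $A$.

To pass from planes to UR sets we adapt the scheme of Bortz and Hofmann \cite{BH}. They assemble an approximating open set from model pieces attached to the stopping time regimes of a corona decomposition. Part of $E$ is discarded, so that the pieces are kept apart by buffer zones, and the Carleson packing measure of the decomposition controls the loss. We assemble a map in the same way, with linear projections as the model pieces. In \cite{BH}, an induction on the packing measure gives up a fixed fraction of the set at each of boundedly many steps. Here $A$ is prescribed, and all of its points may pass through a very large number of regimes. We therefore let both the slope of each piece and the width of its buffer zone be a small power of the local density of $A$. The finite induction is then replaced by a weighted packing estimate. The outcome is a Lipschitz image of $A$ in $\rn$ of measure $\gtrsim H^n(A)$. Along the way we use randomly shifted dyadic grids, as in \cite{NTV}, and the energy method familiar from projection theorems \cite[Chapter 9]{Mat}.

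The proof of Theorem \ref{t2} does not involve the corona decomposition, and Section \ref{s4} can be read on its own. The main step produces the gradient of a convex function, which is obtained by alternating two envelope operations. One of them is the regularization of Lasry and Lions \cite{LL}. To show that the iteration stays bounded we use the sliding paraboloid form of the Aleksandrov--Bakelman--Pucci argument (see \cite{Ca,Sa}).

We now give the definitions needed for Theorem \ref{t1}. Hausdorff measure $H^n$ is normalized to agree with Lebesgue measure $|\cdot|$ on $\rn$, and $\sigma:=H^n|_E$.

\begin{definition}({\bf ADR}).
A closed set $E\subset\rd$ is $n$-dimensional \emph{Ahlfors--David regular} if, for some constant $C$, we have $C^{-1}r^n\le\sigma(B(x,r))\le Cr^n$ whenever $x\in E$ and $0<r<\diam E$.
\end{definition}

\begin{definition}({\bf UR}).
An $n$-dimensional ADR set $E$ is \emph{uniformly rectifiable} if there are $\theta_0,L_0>0$ with the following property. For $x\in E$ and $0<r<\diam E$, some $L_0$-Lipschitz image of a ball of radius $r$ in $\rn$ meets $E\cap B(x,r)$ in a set of measure at least $\theta_0r^n$. The \emph{UR character} of $E$ consists of $\theta_0$, $L_0$ and the ADR constant.
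\end{definition}

\subsection{Further Notation and Definitions}

\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}
\item The constants $c$ and $C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$, $d$ and the UR character of $E$. They never depend on $A$.
\item The letter $Q$ denotes a dyadic cube of $E$, as in Lemma \ref{lcubes}. The letters $I$ and $J$ denote half-open Euclidean cubes in $\rd$, and $\ell(I)$ is the side length of $I$.
\item By Kirszbraun's theorem, a Lipschitz map from a subset of $\rd$ into $\rn$ extends to $\rd$ with the same constant. We use this without further comment.
\end{list}

\begin{lemma}[\cite{DS1,DS2,Ch}]\label{lcubes}
Let $E$ be $n$-dimensional ADR. There are Borel partitions $\dd_k$ of $E$ such that $\dd_{k+1}$ refines $\dd_k$, and
\[
\sqrt d\,2^{-k}\le\diam Q\le C2^{-k},\qquad \sigma(Q)\approx2^{-kn},\qquad Q\in\dd_k.
\]
Here $k$ ranges over $\Z$ if $E$ is unbounded, and otherwise over $k\geq k_0$, where $2^{-k_0}\approx\diam E$.
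\end{lemma}

The factor $\sqrt d$ is obtained from the usual statement by shifting the index $k$. We write $\dd=\bigcup_k\dd_k$, and $\ell(Q)=2^{-k}$ for $Q\in\dd_k$. Cubes of different generations are regarded as distinct, and inclusion between cubes refers to the dyadic tree. For $x\in E$, we let $Q_k(x)$ be the cube of $\dd_k$ which contains $x$.

\section{A weighted corona decomposition and its buffer zones}\label{s2}

We use the corona decomposition of David and Semmes in the following form.

\begin{lemma}[\cite{DS1}, {\cite[Chapter I.3]{DS2}}]\label{lcorona}
Let $E\subset\rd$ be $n$-dimensional UR, and let $\eta>0$. Then $\dd$ is the disjoint union of a family $\B$ of bad cubes and of families $\sbf$, called regimes, with these properties.
\begin{enumerate}
\item Each regime $\sbf$ has a top cube $Q(\sbf)$, and the parent of any other cube of $\sbf$ belongs to $\sbf$.
\item If $\M$ is the family of top cubes, then
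\[
\sum_{Q'\in\M\cup\B,\ Q'\subset Q}\sigma(Q')\le C_\eta\,\sigma(Q),\qquad Q\in\dd.
\]
\item For each $\sbf$ there is a graph $\Gamma_\sbf$ of an $\eta$-Lipschitz function over an $n$-dimensional subspace $V_\sbf$, such that $\dist(y,\Gamma_\sbf)\le\eta\,\ell(Q)$ whenever $Q\in\sbf$, $y\in E$ and $\dist(y,Q)\le\diam Q$.
\end{enumerate}
The constant $C_\eta$ depends only on $\eta$, $n$, $d$ and the UR character of $E$.
\end{lemma}

Our first task is to choose $\eta$. By Lemma \ref{lcubes} and ADR, a Euclidean cube of side $2^{-k}$ meets at most $N_0\lesssim1$ cubes of $\dd_k$. There is $c_0=c_0(n,d,N_0)\in(0,1)$ such that, given at most $N_0$ subspaces of $\rd$ of dimension $n$, some linear map $\pi:\rd\to\rn$ satisfies
\begin{equation}\label{epi}
\|\pi\|\le1,\qquad |\pi v|\geq c_0|v|\quad\text{for every $v$ in any of these subspaces.}
\end{equation}
Indeed, let $\pi$ be a random orthogonal transformation followed by the projection onto the first $n$ coordinates. The least singular value of $\pi|_V$ is almost surely positive, and its distribution is the same for all $n$-dimensional subspaces $V$. It suffices to take $c_0$ so small that this value is below $c_0$ with probability less than $1/N_0$. We apply Lemma \ref{lcorona} with
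\[
\eta:=c_0/24.
\]

For the rest of this section and the next, fix a compact set $A\subset E$ with $\sigma(A)>0$, and let $\mu:=\sigma|_A$. After a dilation by a power of 2, we may suppose that $\dd_0$ is defined and that $\diam A\lesssim1$. From now on only the generations $k\geq0$ are considered.

For $x\in E$ and $k\ge0$, define the \emph{slope}
\[
s_k(x):=\Big(\sup_{r\geq2^{-k}}\frac{\mu(B(x,r))}{r^n}\Big)^{1/(2n)}.
\]
The definition and ADR give, for $x,y\in E$ and $\lambda\geq1$,
\begin{gather}
0<s_k(x)\lesssim1,\qquad s_k(x)\le s_{k+1}(x)\le\sqrt2\,s_k(x),\label{es1}\\
s_k(y)\le(1+\lambda)^{1/2}s_k(x)\quad\text{if }|x-y|\le\lambda2^{-k},\label{es2}\\
\mu\big(B(x,\lambda2^{-k})\big)\le(\lambda2^{-k})^n\,s_k(x)^{2n}.\label{es3}
\end{gather}
For $Q\in\dd_k$ put $s(Q):=\inf_{x\in Q}s_k(x)$. By \eqref{es2}, $s(Q)\approx s_k(x)$ for all $x\in E$ with $\dist(x,Q)\lesssim\ell(Q)$. By \eqref{es1}, $s(Q')\geq s(Q)$ if $Q'$ is a child of $Q$. The \emph{level} of $Q$ is the integer $m$ for which $2^{-m}\le s(Q)<2^{-m+1}$. All levels satisfy $m\geq-C$.

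Let $\T$ consist of the cubes of $\dd_0$, the cubes of $\M\cup\B$, and the cubes whose level differs from that of their parent. Thus
\begin{equation}\label{enotT}
Q\notin\T\ \Longrightarrow\ \text{$Q$ and its parent share a regime and a level.}
\end{equation}

\begin{lemma}\label{lpack}
We have $\displaystyle\sum_{Q\in\T}s(Q)^{2n+1}\sigma(Q)\lesssim\sigma(A)$.
\end{lemma}

\begin{proof}
The maximal cubes of level $m$ are pairwise disjoint, and they lie in
\[
\Big\{x\in E:\ \sup_{r>0}r^{-n}\mu(B(x,r))\geq2^{-2nm}\Big\}.
\]
By the Vitali covering lemma and ADR, their total measure is at most $C2^{2nm}\sigma(A)$. Since the level is monotone along each branch of the tree, a cube of $\T$ of level $m$ is either one of these maximal cubes, or a cube of $\M\cup\B$ contained in one of them. By Lemma \ref{lcorona}\,(2), the cubes of level $m$ therefore contribute at most
\[
C2^{-(2n+1)m}\,2^{2nm}\sigma(A)=C2^{-m}\sigma(A).
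\]
Now sum over $m\geq-C$.
\end{proof}

The set $A$ may be concentrated near the boundaries of the cubes of $\T$. To create buffer zones, we transfer $\T$ to a Euclidean grid, which we are free to move. For $\omega\in[0,1)^d$, the cubes of generation $k\geq0$ in the shifted grid are
\[
\omega+2^{-k}\big(z+[0,1)^d\big),\qquad z\in\Z^d.
\]
Let $\F=\F(\omega)$ be the family of those cubes $J$, of any generation $k\geq0$, which meet $A$ and also meet some $Q\in\T\cap\dd_k$. Every cube of generation 0 which meets $A$ belongs to $\F$. For $J\in\F$ of generation $k$, fix a point $z_J\in A\cap J$ and set $s_J:=s_k(z_J)$.

A cube $Q\in\T$ meets boundedly many $J\in\F$ of its own generation, and $s_J\approx s(Q)$ for each of them. Hence Lemma \ref{lpack} gives, for every $\omega$,
\begin{equation}\label{epack}
\sum_{J\in\F}s_J^{2n+1}\ell(J)^n\lesssim\sigma(A).
\end{equation}

\begin{lemma}\label{lbuffer}
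There are a shift $\omega$ and a Borel set $A'\subset A$, contained in one cube of generation 0, such that $\mu(A')\gtrsim\sigma(A)$, each point of $A'$ lies in only finitely many cubes of $\F$, and
\begin{equation}\label{ebuffer}
\dist(x,\rd\setminus J)\gtrsim s_J\,\ell(J)\qquad\text{whenever }J\in\F,\ x\in A'\cap J.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa>0$. For $Q\in\T\cap\dd_k$, let $Y_Q$ be the set of $x\in A$ with $\dist(x,Q)\le\sqrt d\,\ell(Q)$ which lie within distance $\kappa s(Q)\ell(Q)$ of the boundary of a Euclidean cube of generation $k$. Choose $\omega$ uniformly at random. For a fixed $x$, the last condition holds with probability at most $2d\kappa s(Q)$. By \eqref{es3} and Lemma \ref{lpack},
\[
\mathbb E\sum_{Q\in\T}\mu(Y_Q)\lesssim\kappa\sum_{Q\in\T}s(Q)^{2n+1}\sigma(Q)\lesssim\kappa\,\sigma(A).
\]
We may thus fix $\kappa\approx1$, and then $\omega$, so that $\mu(\bigcup_QY_Q)\le\sigma(A)/2$.

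Let $x\in A\setminus\bigcup_QY_Q$ and $x\in J\in\F$. The cube $J$ meets some $Q\in\T$ of the same generation, so $\dist(x,Q)\le\sqrt d\,\ell(Q)$. Since $x\notin Y_Q$ and $s(Q)\approx s_J$, the inequality in \eqref{ebuffer} holds.

Next, $\sum_{J\in\F}s_J\,\mu(J)<\infty$ by \eqref{es3} and \eqref{epack}. So $\sum_{J\in\F,\,J\ni x}s_J<\infty$ for $\mu$-a.e.\ $x$. Each term of this sum is at least $c\,s_0(x)>0$, so there are only finitely many terms. Remove the exceptional null set. As $\diam A\lesssim1$, a fixed fraction of what remains lies in one cube of generation 0. We let $A'$ be that part.
\end{proof}

We keep this $\omega$ and this $A'$. Let $I\in\F$ have generation $i$. At most $N_0$ regimes contain a cube of $\dd_i$ which meets $I$. Let $\pi_I$ be a linear map satisfying \eqref{epi} for the corresponding subspaces $V_\sbf$.

For $x\in A\cap I$, let $I_x$ be the largest cube of $\F$ with $x\in I_x\subsetneq I$, and put
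\[
x^I:=z_{I_x},\qquad\delta_I(x):=\ell(I_x).
\]
If there is no such cube, put $x^I:=x$ and $\delta_I(x):=0$. In both cases $|x-x^I|\le\sqrt d\,\delta_I(x)$.

\begin{lemma}\label{lcone}
Let $I\in\F$ and $x\in A\cap I$.
\begin{enumerate}
\item If $\delta_I(x)\le2^{-k}\le\ell(I)$, then $s_k(x)\approx s_I$. In particular $s_{I_x}\approx s_I$ when $I_x$ exists.
\item Suppose that $y\in A\cap I$, $y\neq x$ and $|x-y|\geq4\sqrt d\,\delta_I(x)$. Let $k$ be the integer with
\begin{equation}\label{ek}
\sqrt d\,2^{-k-1}<|x-y|\le\sqrt d\,2^{-k}.
\end{equation}
Then $k\geq0$, $s_k(x)\approx s_I$, and $|\pi_I(x-y)|\geq\frac12c_0|x-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell(I)=2^{-i}$ and $\delta_I(x)=2^{-j}$, with $i<j\le\infty$. If $i<l<j$, the Euclidean cube of generation $l$ containing $x$ is not in $\F$, and so $Q_l(x)\notin\T$. By \eqref{enotT}, the cubes $Q_l(x)$ with $i\le l<j$ all have the same level. Together with \eqref{es1} and \eqref{es2}, this proves (1).

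In (2) we have $i\le k\le j-2$, so (1) gives $s_k(x)\approx s_I$. Since $j\geq i+2$, \eqref{enotT} also shows that the cubes $Q_l(x)$ with $i\le l<j$ belong to one regime $\sbf$. The cube $Q_i(x)$ meets $I$, so \eqref{epi} holds for $\pi_I$ on $V_\sbf$.

Apply Lemma \ref{lcorona}\,(3) to $Q_k(x)$, whose diameter is at least $|x-y|$. We find points $x',y'\in\Gamma_\sbf$ within distance $\eta2^{-k}\le2\eta|x-y|$ of $x$ and $y$ respectively. Moreover,
\[
\dist(x'-y',V_\sbf)\le\eta|x'-y'|\le2\eta|x-y|.
\]
Hence $|x-y-v|\le6\eta|x-y|$ for some $v\in V_\sbf$, and
\[
|\pi_I(x-y)|\geq c_0|v|-6\eta|x-y|\geq(c_0-12\eta)|x-y|=\tfrac12c_0|x-y|.\qedhere
\]
\end{proof}

\section{Carleson packing: proof of Theorem \ref{t1}}\label{s3}

Theorem \ref{t1} is reduced to Theorem \ref{t2} by the next statement.

\begin{proposition}\label{pimage}
There is a $C$-Lipschitz map $g:\rd\to\rn$ with $|g(A)|\gtrsim\sigma(A)$.
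\end{proposition}

\begin{proof}
Let $\xi_I$, $I\in\F$, be independent random vectors, uniformly distributed in $[0,1]^n$. For $x\in A'$ define the finite sum
\begin{equation}\label{eg}
g(x):=\sum_{I\in\F,\ I\ni x}s_I\Big(\ell(I)\,\xi_I+\pi_I(x^I-z_I)\Big).
\end{equation}
If $x\in J\in\F$ and $\ell(J)=2^{-j}$, let $g_J(x)$ be the part of this sum with $I\subset J$. By \eqref{es1} and \eqref{es2},
\begin{equation}\label{etail}
|g_J(x)|\lesssim\sum_{k\geq j}2^{-k}s_k(x)\lesssim s_J\,\ell(J).
\end{equation}

Given distinct points $x,y\in A'$, let $I=I(x,y)$ be the smallest cube of $\F$ which contains both. If $I'\in\F$ strictly contains $I$, then $I'_x=I'_y$, so the terms of $g(x)$ and $g(y)$ indexed by $I'$ agree. Therefore
\[
g(x)-g(y)=s_I\,\pi_I(x^I-y^I)+g_{I_x}(x)-g_{I_y}(y),
\]
where a term is omitted if its cube does not exist. From \eqref{etail} and Lemma \ref{lcone}\,(1) we obtain
\begin{equation}\label{emain}
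\big|g(x)-g(y)-s_I\,\pi_I(x-y)\big|\le C_1\,s_I\max\{\delta_I(x),\delta_I(y)\},
\end{equation}
with $C_1\lesssim1$.

\begin{claim}\label{cl1}
For every choice of the vectors $\xi_I$, the map $g$ is $C$-Lipschitz on $A'$.
\end{claim}

If $I_x$ exists, then $y\notin I_x$ by the minimality of $I$. So \eqref{ebuffer} and Lemma \ref{lcone}\,(1) give $s_I\delta_I(x)\lesssim|x-y|$. This is trivially true if $I_x$ does not exist, and the same bound holds for $\delta_I(y)$. Since $s_I\lesssim1$, the claim follows from \eqref{emain}.

\begin{claim}\label{cl2}
For $r>0$ let
\[
\mathcal E(r):=r^{-n}(\mu\times\mu)\big(\{(x,y)\in A'\times A':\ |g(x)-g(y)|\le r\}\big).
\]
Then $\mathbb E\,\mathcal E(r)\lesssim\sigma(A)$.
\end{claim}

The diagonal has $(\mu\times\mu)$-measure zero. Put $\Lambda:=\max\{4\sqrt d,\,4C_1/c_0\}$. We divide the pairs of distinct points into two classes, which do not depend on the random vectors. In both cases $I=I(x,y)$.

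\smallskip
\noindent\textbf{Case 1:} $|x-y|\geq\Lambda\max\{\delta_I(x),\delta_I(y)\}$. Let $k$ be as in \eqref{ek}. By \eqref{emain} and Lemma \ref{lcone}\,(2),
\[
|g(x)-g(y)|\geq\tfrac14c_0\,s_I|x-y|\gtrsim2^{-k}s_k(x).
\]
Fix $x$, and consider the points $y$ in this case for which $|g(x)-g(y)|\le r$. If there are any, let $k\geq0$ be the smallest integer which arises from one of them. Then all of them lie in $B(x,2\sqrt d\,2^{-k})$, and $2^{-k}s_k(x)\lesssim r$. By \eqref{es3} and \eqref{es1}, their $\mu$-measure is at most
\[
C\big(2^{-k}s_k(x)\big)^n s_k(x)^n\lesssim r^n.
\]
Integrating in $x$, we see that these pairs contribute at most $C\sigma(A)$ to $\mathcal E(r)$.

\smallskip
\noindent\textbf{Case 2:} $|x-y|<\Lambda\max\{\delta_I(x),\delta_I(y)\}$. By symmetry it is enough to treat the pairs with $\delta_I(x)\geq\delta_I(y)$. Then $J:=I_x$ exists, and
\begin{equation}\label{eclose}
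x\in J,\qquad y\notin J,\qquad|x-y|<\Lambda\,\ell(J).
\end{equation}
The vector $\xi_J$ enters $g(x)$ with coefficient $s_J\ell(J)$, and does not enter $g(y)$. Conditioning on all the other vectors, we get
\[
\mathbb P\big(|g(x)-g(y)|\le r\big)\lesssim\frac{r^n}{(s_J\ell(J))^n}.
\]
For a given $J$, the pairs satisfying \eqref{eclose} have $(\mu\times\mu)$-measure at most $C(s_J^{2n}\ell(J)^n)^2$, by \eqref{es3}. The expected contribution of Case 2 to $\mathcal E(r)$ is therefore at most
\[
C\sum_{J\in\F}s_J^{3n}\,\ell(J)^n\lesssim\sum_{J\in\F}s_J^{2n+1}\ell(J)^n\lesssim\sigma(A),
\]
by \eqref{epack}. This proves Claim \ref{cl2}.

\smallskip
By Fatou's lemma we can fix the vectors $\xi_I$ so that $\mathcal E(r)\lesssim\sigma(A)$ along a sequence $r\to0$. Using Claim \ref{cl1}, extend $g$ to a $C$-Lipschitz map on $\rd$. Let $K_r$ be the $r$-neighborhood of the compact set $g(A)$, and for $p\in\rn$ set
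\[
h_r(p):=r^{-n}\mu\big(\{x\in A':\ |g(x)-p|<r/2\}\big).
\]
This function vanishes outside $K_r$. By Fubini's theorem, $\int h_r\approx\mu(A')\gtrsim\sigma(A)$ and $\int h_r^2\lesssim\mathcal E(r)$. Along our sequence, the Cauchy--Schwarz inequality gives
\[
\sigma(A)^2\lesssim|K_r|\int h_r^2\lesssim|K_r|\,\sigma(A).
\]
Since $|K_r|\to|g(A)|$ as $r\to0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If $\sigma(A)=0$, take $f=0$. Otherwise divide the map of Proposition \ref{pimage} by a constant, to obtain a 1-Lipschitz map $g$ with $|g(A)|\gtrsim\sigma(A)$. Then compose $g$ with the map which Theorem \ref{t2} provides for the compact set $g(A)$.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

In this section we work in $\rn$, ``periodic'' means $\Z^n$-periodic, and $q(x):=|x|^2/2$. The theorem will be deduced from its periodic counterpart.

\begin{lemma}\label{lper}
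Let $F\subset\rn$ be closed and periodic, and let $\theta:=|F\cap[0,1)^n|$. Suppose that $0<m<1$ and
\begin{equation}\label{em}
(1-m)^n>1-\theta.
\end{equation}
Then there is a convex function $u\in C^1(\rn)$ such that $u-mq$ is periodic, $\nabla u$ is 1-Lipschitz, and
\[
\nabla u(F)=\rn.
\]
\end{lemma}

\begin{proof}
Let $\X$ be the class of convex functions $v:\rn\to\mathbb R$ for which $v-mq$ is periodic, that is,
\begin{equation}\label{eper}
v(x+z)=v(x)+m\,z\cdot x+m\,q(z),\qquad x\in\rn,\ z\in\Z^n.
\end{equation}
For $v\in\X$ the function $v-mq$ is continuous and bounded. We define two envelopes:
\begin{align*}
\CC v(x)&:=\sup\{b(x):\ b\text{ affine},\ b\le v\text{ on }F\},\\
\PP v(x)&:=\inf\{q(x)+b(x):\ b\text{ affine},\ q+b\geq v\text{ on }\rn\}.
\end{align*}

\begin{claim}\label{cl3}
If $v\in\X$, then $\CC v$ and $\PP v$ belong to $\X$, and both are $\geq v$. Moreover $\CC v=v$ on $F$, and $q-\PP v$ is convex.
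\end{claim}

The function $\CC v$ is convex, and $\CC v\le v$ on $F$. By \eqref{em}, $F$ is nonempty, so it contains a translate of $\Z^n$. Its convex hull is then $\rn$, and so $\CC v$ is finite. Since $v$ is the supremum of its affine minorants, $\CC v\geq v$.

Clearly $\PP v\geq v$, and $q-\PP v$ is a supremum of affine functions. The functions $q+b$ are exactly those of the form $q(\cdot-y)+\gamma$, with $y\in\rn$ and $\gamma\in\mathbb R$. Such a function lies above $v$ if and only if
\[
\gamma\geq\widetilde v(y):=\sup_{h\in\rn}\big(v(y+h)-q(h)\big).
\]
Here $\widetilde v$ is finite because $m<1$, and it is convex because it is a supremum of convex functions of $y$. Thus
\[
\PP v(x)=\inf_{y\in\rn}\big(\widetilde v(y)+q(x-y)\big)
\]
is finite. It is convex, being the infimum over $y$ of a convex function of $(x,y)$.

Finally, both envelopes commute with integer translations and with the addition of affine functions. They therefore preserve \eqref{eper}, and Claim \ref{cl3} is proved.

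\smallskip
If $w$ and $q-w$ are both convex, then $0\le D^2w\le\mathrm{Id}$ in the sense of distributions. By mollification, $w$ is then $C^1$ and $\nabla w$ is 1-Lipschitz. This applies to each of the functions
\[
u_0:=mq,\qquad u_{k+1}:=\PP(\CC u_k),\quad k\geq0.
\]
They belong to $\X$ and satisfy
\begin{equation}\label{emono}
u_k\le\CC u_k\le u_{k+1}.
\end{equation}
The next claim keeps this sequence from tending to infinity.

\begin{claim}\label{cl4}
For every $k$ there is a point $x$ with $u_k(x)=u_0(x)$.
\end{claim}

Using \eqref{em}, choose $t$ with $\max\{m,\frac12\}<t<1$ and $(1-m/t)^n>1-\theta$. Let $Z$ be the set of points $x$ for which there is an affine function $b$ such that
\[
u_k\le tq+b\ \text{ on }\rn,\qquad\text{with equality at }x.
\]
The set $Z$ is periodic by \eqref{eper}. It is closed, since $b$ is determined continuously by $x$, $u_k(x)$ and $\nabla u_k(x)$.

Put $\Phi(x):=tx-\nabla u_k(x)$. Almost everywhere, the derivative of this Lipschitz map is symmetric, with eigenvalues in $[t-1,t]\subset[-t,t]$. So $\Phi$ is $t$-Lipschitz. For each $p\in\rn$, the function $tq(y)-u_k(y)-p\cdot y$ tends to $+\infty$ as $|y|\to\infty$, because $t>m$. A point $x$ where it is minimal belongs to $Z$ and satisfies $\Phi(x)=p$. Hence $\Phi(Z)=\rn$.

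By \eqref{eper}, $\Phi(x+z)=\Phi(x)+(t-m)z$ for $z\in\Z^n$. Thus the translates of $\Phi(Z\cap[0,1]^n)$ by the lattice $(t-m)\Z^n$ cover $\rn$, and so
\[
(t-m)^n\le\big|\Phi(Z\cap[0,1]^n)\big|\le t^n\,\big|Z\cap[0,1]^n\big|.
\]
By the choice of $t$ we get $|Z\cap[0,1]^n|>1-\theta$. Consequently there is a point $x\in Z\cap F$. Let $\psi=tq+b$ be the function which touches $u_k$ from above at $x$.

We show by downward induction that $u_j(x)=\psi(x)$ for $j=k,k-1,\dots,0$. Suppose that this holds for some $j$ with $1\le j\le k$, and let $v:=\CC u_{j-1}$. By \eqref{emono}, $v\le u_k\le\psi$. Assume that $v(x)<\psi(x)$. Then the continuous function
\[
\psi+(1-t)\,q(\cdot-x)-v
\]
is positive everywhere and tends to $+\infty$ at infinity, so it is bounded below by some $\varepsilon>0$. The function $\psi+(1-t)q(\cdot-x)-\varepsilon$ thus lies above $v$, and it differs from $q$ by an affine function. It follows that $u_j(x)=\PP v(x)\le\psi(x)-\varepsilon$, a contradiction. Therefore $v(x)=\psi(x)$. Since $x\in F$, we also have $v(x)=u_{j-1}(x)$. This completes the induction and proves Claim \ref{cl4}.

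\smallskip
The function $u_k-u_0$ is nonnegative and periodic. Its gradient is 1-Lipschitz, since its Hessian has eigenvalues in $[-m,1-m]$. By Claim \ref{cl4}, it vanishes on a translate of $\Z^n$, and so does its gradient. Hence
\[
0\le u_k-u_0\le n/8,\qquad|\nabla(u_k-u_0)|\le\sqrt n/2.
\]
By monotonicity, periodicity and equicontinuity, $u_k$ increases uniformly to a function $u\in\X$. Since $q-u$ is convex as well, $u$ is $C^1$ and $\nabla u$ is 1-Lipschitz.

Let $p\in\rn$. The function $u(y)-p\cdot y$ tends to $+\infty$ at infinity, so it attains its minimum $\gamma$ over the closed set $F$ at some point $x\in F$. Put $\varepsilon_k:=\sup(u-u_k)$. Then $p\cdot y+\gamma-\varepsilon_k\le u_k(y)$ for $y\in F$. By the definition of $\CC$ and \eqref{emono},
\[
p\cdot y+\gamma-\varepsilon_k\le\CC u_k(y)\le u(y)\qquad\text{for all }y\in\rn.
\]
Letting $k\to\infty$, we find that $x$ minimizes $u(y)-p\cdot y$ over all of $\rn$. Thus $\nabla u(x)=p$.
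\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We may assume that $|A|>0$ and then, by dilation, that $|A|=2^n$. Sort the cubes $z+[0,1]^n$, $z\in\Z^n$, into $2^n$ classes according to the residue of $z$ modulo $2\Z^n$. For one of these classes, the nonempty intersections $A_1,\dots,A_M$ of its cubes with $A$ satisfy $\sum_i|A_i|\geq1$. They are compact, and their mutual distances are at least 1.

Let $\tau_1,\dots,\tau_M$ be independent and uniformly distributed in $[0,1]^n$, and set
\[
K:=\bigcup_i(A_i+\tau_i),\qquad F:=K+\Z^n.
\]
Then $F$ is closed and periodic. A given point belongs to $A_i+\tau_i+\Z^n$ with probability $|A_i|$, so
\[
\mathbb E\,\big|F\cap[0,1)^n\big|=1-\prod_i(1-|A_i|)\geq1-e^{-1}>\tfrac12.
\]
Fix the $\tau_i$ so that $\theta:=|F\cap[0,1)^n|>1/2$. The map $T$ defined by $T(x)=x+\tau_i$ on $A_i$ has Lipschitz constant at most $1+\sqrt n\le2\sqrt n$. Extend it to $\rn$, and note that $T(A)\supset K$.

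Take $m:=1/(2n)$. Then $(1-m)^n\geq1/2>1-\theta$, and we let $u$ be the function given by Lemma \ref{lper}. The folding map
\[
\varphi(p):=\big(\dist(p_1,m\Z),\dots,\dist(p_n,m\Z)\big)
\]
is 1-Lipschitz, and maps $\rn$ onto $[0,m/2]^n$. Since $\nabla u(x+z)=\nabla u(x)+mz$ for $z\in\Z^n$, the composition $\varphi\circ\nabla u$ is periodic. Therefore
\[
\varphi(\nabla u(K))=\varphi(\nabla u(F))=\varphi(\rn)=\big[0,\tfrac1{4n}\big]^n.
\]
The map $f:=(2\sqrt n)^{-1}\,\varphi\circ\nabla u\circ T$ is 1-Lipschitz, and $f(A)=f(\rn)=[0,a]^n$ with
\[
a=\frac1{8n^{3/2}}=\frac{|A|^{1/n}}{16\,n^{3/2}}.\qedhere
\]
\end{proof}

We finish with the discrete statement.

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem \ref{t2} to $A:=Y+[-\frac12,\frac12]^n$, which has measure $\#Y$. Every point of $[0,a]^n$ is within distance $\sqrt n/2$ of $f(Y)$. Divide $[0,a]^n$ into $N^n$ equal cubes, indexed in the natural way by $\{1,\dots,N\}^n$. Their side length is $a/N\geq2\sqrt n$, so each of them has a point of $f(Y)$ in its interior.

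For $x\in Y$, let $G(x)$ be the index of a cube which contains $f(x)$. Then $G$ is surjective. For distinct $x,y\in Y$ we have $|x-y|\geq1$, and so
\[
|G(x)-G(y)|\le\frac Na\,|f(x)-f(y)|+\sqrt n\le(1+\sqrt n)\,|x-y|.\qedhere
\]
\end{proof}

\end{document}
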